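\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\app}{\omega^{\mathrm{app}}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\re}{Re}

\title{The optimal rate of convergence for the maximum of the\\ two-dimensional discrete Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

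\begin{document}
\maketitle

\begin{abstract}
We expand the mean of the maximum of the discrete Gaussian free field on an $N\times N$ box up to an error $O(1/\log N)$, and show that the correspondingly centered maximum converges in total variation at rate $1/\log N$. No centering gives a faster rate.
\end{abstract}

\section{Introduction}
Let $V_N=([0,N)\cap\Z)^2$. The discrete Gaussian free field (GFF) $\{\eta_{v,N}:v\in V_N\}$ is the centered Gaussian process that vanishes on the inner boundary $\partial V_N$ and whose covariance is the Green function of simple random walk killed on $\partial V_N$. We study $\eta_N^*=\max_v\eta_{v,N}$. Its leading order was found in \cite{BDG}. With
\[
m_N=2\sqrt{2/\pi}\,\big(\log N-\tfrac38\log\log N\big),
\]
tightness of $\eta_N^*-m_N$ was proved in \cite{BZ}, and tail estimates in \cite{Ding,DZ}. Bramson, Ding and Zeitouni \cite{BDZ} then proved that $\eta_N^*-m_N$ converges in distribution to a randomly shifted Gumbel law $\mu_\infty$. Biskup and Louidor \cite{BL16,BL18,BL20} extended this to the extremal process and to general domains, and other logarithmically correlated fields were treated in \cite{Madaule,DRZ}.

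These limit theorems are qualitative. To our knowledge, no rate of convergence has been obtained, and no term of $\E\eta_N^*$ beyond the constant has been identified. We determine the next two terms and the exact order of the remaining error. Put
\[
\hat m_N=m_N-\frac{3}{2\sqrt{\log N}}+\frac{9(5-6\log2)}{16\sqrt{2\pi}}\,\frac{\log\log N}{\log N}.
\]

\begin{theorem}\label{thm-main}
There is a constant $C$ such that, for all $N\ge3$,
\[
\sup_{A\subset\R\ \mathrm{Borel}}\big|\P(\eta_N^*-\hat m_N\in A)-\mu_\infty(A)\big|\le\frac C{\log N},
\qquad
\Big|\E\eta_N^*-\hat m_N-\int x\,d\mu_\infty(x)\Big|\le\frac C{\log N}.
\]
\end{theorem}

The rate cannot be improved by changing the centering, even if one only compares distribution functions.

\begin{theorem}\label{thm-opt}
There is a constant $c>0$ such that, for all large $N$,
\[
\inf_{a\in\R}\,\sup_{x\in\R}\big|\P(\eta_N^*-a\le x)-\mu_\infty((-\infty,x])\big|\ge\frac c{\log N}.
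\]
\end{theorem}

The density $\rho$ of $\mu_\infty$ has a bounded derivative (see Section \ref{sec-proofs}). Theorem \ref{thm-main} therefore also gives the exact speed in the theorem of \cite{BDZ}: uniformly in $x$,
\[
\P(\eta_N^*-m_N\le x)=\mu_\infty((-\infty,x])+\frac{3\rho(x)}{2\sqrt{\log N}}+O\Big(\frac{\log\log N}{\log N}\Big).
\]

The closest earlier results concern the Fisher--KPP equation $u_t=u_{xx}+u(1-u)$, which governs the maximum of branching Brownian motion. For step initial data its front is located at
\[
X(t)=2t-\tfrac32\log t+x_0-\frac{3\sqrt\pi}{\sqrt t}+\tfrac98(5-6\log2)\frac{\log t}t+O(1/t).
\]
The $t^{-1/2}$ term was predicted by Ebert and van Saarloos \cite{EvS} and proved by Nolen, Roquejoffre and Ryzhik \cite{NRR}. The next term was predicted by Berestycki, Brunet and Derrida \cite{BBD1,BBD2} and proved by Graham \cite{Graham}. Up to a constant and $O(1/\log N)$, our $\hat m_N$ equals $X(2\log N)/\sqrt{2\pi}$. Thus both corrections persist for the GFF, although the law of its maximum satisfies no closed equation.

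Here is an outline of the proof. We consider the probability that the field crosses a harmonic obstacle $f$. The decomposition into coarse and fine fields used in \cite{BDZ} gives a recursion for this functional of $f$, with an error that is polynomially small in $N$. Averaging over a particular Gaussian obstacle turns the linear part of the recursion into the one-dimensional heat semigroup, and the nonlinear part into a sink localized at the front. We compare the averaged equation with an explicit approximate solution, following the general strategy of \cite{NRR,Graham}. The moments of the error are controlled by a version of the Laplace transform identity of \cite{BBD2}. This shows that the averaged error is at most a constant times the error over all obstacles, plus an explicit term. A mixing estimate for the coarse field and the recurrence of one-dimensional random walk then turn this bound into a contraction.

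Section \ref{sec-rec} sets up the recursion and states the main estimate, Theorem \ref{thm-func}. Section \ref{sec-prelim} contains the estimates on the field. The averaged equation is studied in Section \ref{sec-scalar}, and Theorem \ref{thm-func} is proved in Section \ref{sec-contr}. Theorems \ref{thm-main} and \ref{thm-opt} are deduced in Section \ref{sec-proofs}.

\medskip\noindent{\bf Notation.}
The positive constants $c,C$ may change from line to line, and subscripts show what they depend on. We write $F\lesssim G$ for $F\le CG$, and $F\asymp G$ if also $G\lesssim F$. The norm in $L^q(\P)$ is $\|\cdot\|_q$. The centered Gaussian density of variance $s$ is $\gamma_s$, and $P_s\varphi=\gamma_s*\varphi$. Throughout,
\[
\tau=\log2,\qquad\theta=\tfrac1{100},\qquad p=2-\theta,\qquad\kappa=\tfrac14,\qquad q=\tfrac{11}{10}.
\]

\section{The recursion and the main estimate}\label{sec-rec}
\subsection{Harmonic obstacles}
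For a simply connected domain $D$, let $G_D$ be its Green function and $r_D$ its conformal radius, so that $G_D(z,w)=-\log|z-w|+\log r_D(z)+o(1)$ as $w\to z$. Let $S=(0,1)^2$, $r=r_S$ and $d(z)=\mathrm{dist}(z,\partial S)$. Then $r\asymp d$ and $r<1$. For $f$ harmonic on $S$, put
\[
W(f)=\int_Se^{-pf}r^{2p-2-\kappa}\,dz,\qquad H(f)=\int_Se^{-2f}r^2\,dz.
\]
Let $\cH$ be the set of harmonic $f$ with $W(f)<\infty$. It contains the constants. A \emph{functional} is a measurable map $A:\cH\to\R$, and its norm is $\|A\|=\sup_f|A(f)|/W(f)$.

For real $t\ge2$, let $M=\lfloor e^t\rfloor$ and $h_v^t=\sqrt{\pi/2}\,\eta_{v,M+1}$ for $v\in\{1,\dots,M-1\}^2$. Define
\[
U_t(f)=\P\big(h_v^t>2t+f(v/M)\text{ for some }v\big),
\]
\[
\sigma_t=-\tfrac34\log t+\varsigma_t,\qquad
\varsigma_t=-\frac{3\sqrt{2\pi}}{4\sqrt t}+\frac{9(5-6\log2)}{32}\,\frac{\log t}t.
\]
The next proposition is a reformulation of known results.

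\begin{prop}\label{prop-limit}
There is a random measure $Z$ on $S$, with $0<Z(S)<\infty$ a.s., such that for all $f\in\cH$,
\[
\lim_{t\to\infty}U_t(f+\sigma_t)=U_\infty(f):=1-\E\exp\Big(-\int_Se^{-2f}dZ\Big).
\]
\end{prop}

Since $xe^{-x}\le1-e^{-x}$, we have, for $y$ in a bounded set,
\begin{equation}\label{eq-lip}
|U_\infty(f+y)-U_\infty(f)|\lesssim|y|\,U_\infty(f).
\end{equation}

\subsection{The coarse field and the recursion}
Let $\cQ_k$ be the set of the $4^k$ open dyadic squares of side $2^{-k}$ in $S$. For $Q\in\cQ_k$, let $z_Q$ be its center and $\iota_Q:S\to Q$ the homothety. The coarse field $\Phi_k$ is the centered Gaussian field with covariance $G_S-\sum_{Q\in\cQ_k}G_Q$. It is harmonic in each $Q$, with variance $\log(r/r_Q)$. For $f\in\cH$ put
\[
f_Q=(f-\Phi_k)\circ\iota_Q+2k\tau.
\]
Define, for $[0,1]$-valued $A$ in the last two cases,
\[
LA(f)=\sum_{Q\in\cQ_1}\E A(f_Q),\qquad
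\cT A(f)=1-\E\prod_{Q\in\cQ_1}(1-A(f_Q)),\qquad
\cN A=LA-\cT A.
\]
These operators commute with adding a constant to $f$. Adding covariances shows that $L^kA(f)=\sum_{Q\in\cQ_k}\E A(f_Q)$.

Let $\Theta$ be the centered Gaussian harmonic function on $S$ with covariance $-\log|z-w|-G_S(z,w)$; it is constructed in \eqref{eq-theta} below. Its variance is $-\log r$. The \emph{average} of a functional is the function
\[
\av A(y)=e^{2y}\,\E A(y-\Theta),\qquad y\in\R.
\]
We use the exact scale invariance of the kernel $-\log|z-w|$, which is familiar from multiplicative chaos \cite{RV}. Take $\Theta$ and $\Phi_1$ independent. Then $(\Theta+\Phi_1)\circ\iota_Q$ is distributed as $\Theta$ plus an independent $N(0,\tau)$ constant. Since $4e^{-4\tau+2x}\gamma_\tau(x)=\gamma_\tau(x-2\tau)$, it follows that
\begin{equation}\label{eq-heat}
\av{LA}=P_\tau\av A.
\end{equation}
Note also that $\av H=1$ and $\av W(y)=Ce^{\theta y}$.

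\begin{prop}\label{prop-rec}
For $t\ge3$, the functional $\cE_t=U_t-\cT U_{t-\tau}$ satisfies
\[
\|\cE_t\|\lesssim e^{-ct},\qquad\av{|\cE_t|}(y)\lesssim e^{-ct-c|y|}.
\]
\end{prop}

For $t\ge10$ and integers $k$ with $0\le k\tau\le t/2$, write
\[
U_{t,k}=U_{t-k\tau}(\cdot+\sigma_t),\qquad\cE_{t,k}=\cE_{t-k\tau}(\cdot+\sigma_t),\qquad D_{t,k}=U_{t,k}-U_\infty.
\]
Also write $D_t=U_t(\cdot+\sigma_t)-U_\infty$ for all $t\ge2$. Since $|\sigma_t|\lesssim\log t$, the $\cE_{t,k}$ obey the bounds of Proposition \ref{prop-rec}, with a smaller $c$. We have $U_{t,k}=\cT U_{t,k+1}+\cE_{t,k}$, and letting $t\to\infty$ gives $U_\infty=\cT U_\infty$. Hence
\begin{equation}\label{eq-duhamel}
D_t=L^kD_{t,k}-\sum_{j=0}^{k-1}L^j\big(\cN U_{t,j+1}-\cN U_\infty-\cE_{t,j}\big).
\end{equation}
Moreover, with $\delta=\sigma_t-\sigma_{t-k\tau}=O(k/t)$,
\begin{equation}\label{eq-shift}
D_{t,k}(f)=D_{t-k\tau}(f+\delta)+U_\infty(f+\delta)-U_\infty(f).
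\end{equation}
Our main estimate is the following.

\begin{theorem}\label{thm-func}
$\|D_t\|\lesssim1/t$ for all $t\ge2$.
\end{theorem}

\section{Preliminaries}\label{sec-prelim}
\subsection{The weights}
Fix a Whitney cover of $S$ by squares $B$ of side $\delta_B$. We choose it so that the concentric squares $4B$ lie in $S$, have bounded overlap, and satisfy $d\asymp\delta_B$ on $4B$. The exponential of a harmonic function is subharmonic, so
\begin{equation}\label{eq-sub}
\sup_Be^{-pf}\lesssim\delta_B^{-2}\int_{4B}e^{-pf}.
\end{equation}
Let $\cQ_k^\circ=\{Q\in\cQ_k:d(z_Q)\ge10\cdot2^{-k}\}$.

\begin{lemma}\label{lem-W}
{\rm(a)} For $f\in\cH$ we have $e^{-pf}r^{2p}\lesssim W(f)$ on $S$. Hence $e^{-2f}r^2\lesssim W(f)^{\theta/p}e^{-pf}r^{2p-2}$ and $H\lesssim W^{2/p}$.

{\rm(b)} $LH=H$, $\ L^kW\lesssim2^{k\theta^2/2}W$, and $\sum_{Q\in\cQ_k\setminus\cQ_k^\circ}\E W(f_Q)\lesssim2^{-\kappa k}W(f)$.

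{\rm(c)} If $\Xi$ is a centered Gaussian harmonic function with $\var\Xi\le s-\log r$, then $\|W(-\Xi)\|_q\lesssim e^{qp^2s/2}$.
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq-sub}. For $Q\in\cQ_k$, a change of variables gives $\E H(f_Q)=\int_Qe^{-2f}r^2$ and
\[
\E W(f_Q)=2^{-\kappa k}\int_Qe^{-pf}r^{2p-2-\kappa}\,(r/r_Q)^{\kappa+\theta^2/2}.
\]
As $\kappa+\theta^2/2<1$, the mean of the last factor over a Whitney square $B$ is at most $C(1+2^k\delta_B)^{\kappa+\theta^2/2}$. The squares of $\cQ_k\setminus\cQ_k^\circ$ meet only those $B$ with $\delta_B\lesssim2^{-k}$. Now (b) follows from \eqref{eq-sub}. For (c), Minkowski's inequality bounds the norm by $e^{qp^2s/2}\int r^{-qp^2/2+2p-2-\kappa}$, and the exponent of $r$ exceeds $-1/2$.
\end{proof}

\begin{lemma}\label{lem-N}
If $A,A'$ take values in $[0,1]$ and $\|A\|,\|A'\|\lesssim1$, then
\[
|\cN A-\cN A'|\lesssim\|A-A'\|\,L(W\wedge W^q),\qquad
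\av{|\cN A-\cN A'|}(y)\lesssim\|A-A'\|\,e^{-\theta|y|}.
\]
\end{lemma}
\begin{proof}
On $[0,1]^4$, the partial derivatives of $\sum a_i-1+\prod(1-a_i)$ lie between $0$ and $1\wedge\sum a_i$. With $X=\max_QW(f_Q)$, the difference at $f$ is therefore at most $C\|A-A'\|\,\E[X(1\wedge X)]$, and $X(1\wedge X)\le X\wedge X^q$. By Lemma \ref{lem-W}(c), $\av{W\wedge W^q}(y)\lesssim e^{\theta y}\wedge e^{(2-pq)y}\le e^{-\theta|y|}$. Now apply \eqref{eq-heat}.
\end{proof}

\subsection{Tail estimates}
We use the standard estimate $\var h_v^t=t+\log r(v/M)+O(1)$ and the tightness proved in \cite{BZ}. We also use \cite[Lemma 3.8]{BDZ}, which in our normalization gives
\begin{equation}\label{eq-BDZ}
\P(\max h^t>2t+\sigma_t+y)\lesssim ye^{-2y},\qquad y\ge1,\ t\ge2.
\end{equation}

\begin{lemma}\label{lem-tail}
{\rm(a)} $U_t\lesssim H$, and $\av{U_t}(y)\lesssim e^{\lambda^2t/2-\lambda y}$ for $0\le\lambda\le1$.

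{\rm(b)} $U_t(f+\sigma_t)\lesssim W(f)$. If only vertices with $d(v/M)\le\delta$ are considered, the bound improves to $C\delta^{\kappa/2}W(f)$.

{\rm(c)} With $S_0=[\frac14,\frac34]^2$, we have $1-U_t(f+\sigma_t)\le C_n\exp(n\sup_{S_0}f)$ for every $n\ge1$.
\end{lemma}
\begin{proof}
(a) A union bound and the exponential Chebyshev inequality with parameter $2$ give
\begin{equation}\label{eq-first}
U_t(f)\lesssim M^{-2}\sum_ve^{-2f(v/M)}r(v/M)^2\lesssim H(f),
\end{equation}
where the last step uses subharmonicity. For the second bound, apply the same argument with parameter $2+\lambda$ to $h_v^t+\Theta(v/M)$, whose variance is at most $t+C$.

(b) We claim that, for each Whitney square $B$ and all $y\in\R$,
\[
\P\big(\max_{v/M\in B}h_v^t>2t+\sigma_t+y\big)\lesssim e^{-py}\delta_B^{2p-\kappa/2}.
\]
If $M\delta_B$ is bounded, then $B$ contains boundedly many vertices, each of bounded variance, and none unless $M\delta_B\gtrsim1$. The claim is then immediate. Otherwise, write $h^t$ on a lattice box approximating $3MB$ as a Dirichlet field plus an independent discrete harmonic field $\phi$. The variance of $\phi$ is bounded on $2MB$, so $\E\max_{MB}e^{p\phi}\lesssim1$ by subharmonicity. Apply \eqref{eq-BDZ}, in the weaker form $Ce^{-py}$ valid for all real $y$, to the Dirichlet field. Its time parameter is $t'=t+\log\delta_B+O(1)$, and $\sigma_{t'}-\sigma_t\le C+C\log\log(3/\delta_B)$. This proves the claim. Take $y=\inf_Bf$, sum over $B$ and use \eqref{eq-sub}.

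(c) We follow the argument of \cite{Ding}. It suffices to bound the probability that $h^t\le2t+\sigma_t-y$ on $MS_0$, for large $y$. If $y\le\sqrt M$, place $cy^2$ disjoint boxes of side $\lfloor M/y\rfloor$ in $MS_0$. By tightness and (b), with probability at least $1/2$ the Dirichlet field in such a box exceeds $2t+\sigma_t-C\log y$ at a vertex whose distance from the boundary of the box is at least $cM/y$. These fields are independent of each other and of the harmonic remainder, whose variance at such a vertex is at most $C\log y$. The probability is thus at most $2^{-cy^2}+e^{-cy^2/\log y}$. If $y>\sqrt M$, a single vertex gives the bound $e^{-cy^2/\log y}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-limit}]
Consider the vertices at which $h^t$ is maximal within distance $M^{1/3}$. By \cite[Theorem 1.1]{BL16}, the points $(v/M,h_v^t-2t-\sigma_t)$ converge to a Poisson process with random intensity $Z(dz)\otimes2e^{-2y}dy$, where $0<Z(S)<\infty$. Fix a level $2t+\sigma_t-y$. By \cite[Theorem 1.1]{DZ}, with probability tending to one no two vertices above this level are at a distance between $M^{1/4}$ and $M^{1/2}$. Each vertex above the level is then within distance $M^{1/4}$ of a local maximum that is at least as high. Since $f$ is continuous on compact subsets of $S$, and Lemma \ref{lem-tail}(b) controls the vertices near $\partial S$ uniformly in $t$, the limit follows.
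\end{proof}

Parts (b) and (c) of Lemma \ref{lem-tail} now hold also for $U_{t,k}$ and $U_\infty$. In particular, $\|D_t\|\lesssim1$. Let $\Xi$ be a centered Gaussian harmonic function with $\var\Xi\le C-\log r$. Then $\E\sup_{S_0}e^{-n\Xi}\le C_n$ by subharmonicity, so (c) gives
\begin{equation}\label{eq-left}
\big\|1-(U_{t,k}\wedge U_\infty)(y-\Xi)\big\|_{22}\lesssim1\wedge e^{3y}.
\end{equation}

\subsection{Proof of the recursion}
We need a Gaussian comparison inequality. It combines \cite[Proposition 2.1]{CCKK} with Nazarov's inequality \cite[Lemma A.1]{CCK}.

\begin{lemma}\label{lem-CCK}
Let $X,X'$ be centered Gaussian vectors in $\R^n$, $n\ge2$, whose variances are at least $1$ and whose covariances differ entrywise by at most $\epsilon$. Then, for $y,y'\in\R^n$,
\[
|\P(X\le y)-\P(X'\le y')|\lesssim\sqrt\epsilon\log n+|y-y'|_\infty\sqrt{\log n}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-rec}]
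We first show that
\begin{equation}\label{eq-E}
|\cE_t(f)|\lesssim e^{-c_0t}(1+W(f))
\end{equation}
for some $c_0\in(0,1)$. We may assume that $t$ is large and $W(f)\le e^t$. Let $M=\lfloor e^{t-\tau}\rfloor$ and $M'=\lfloor e^t\rfloor\in\{2M,2M+1\}$, and let $X=h^t$. Define $X'$ by placing independent copies of $h^{t-\tau}$ in the four boxes $2MQ$, $Q\in\cQ_1$, and adding $\Phi_1(v/2M)$. Then $\cT U_{t-\tau}(f)$ is the probability that $X'_v>2t+f(v/2M)$ for some $v$.

Put $\delta=e^{-t/10}$. Call $v$ \emph{good} if $v/2M\in S$ is at distance at least $\delta$ from $\bigcup_Q\partial Q$. Both fields have variance at most $t+\log r+C$. As in \eqref{eq-first}, the probability that either field crosses at a vertex that is not good is at most $C\int_Ee^{-2f}r^2$, where $E\subset S$ is the $3\delta$-neighborhood of $\bigcup\partial Q$. Split $E$ according to whether $r\le\delta^{1/4}$. Lemma \ref{lem-W}(a) then bounds the integral by $C\delta^{\kappa/4}W(f)^{2/p}$. Being at most $1$, the probability is at most $Ce^{-ct}W(f)$.

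Next we compare covariances at good vertices. Let $\mathfrak a(x)=\log|x|+k_0+O(|x|^{-2})$ be $\pi/2$ times the potential kernel of simple random walk \cite[Theorem 4.4.4]{LL}. Let $\Gamma(z,w)=G_S(z,w)+\log|z-w|$. If $d(w)\gtrsim\delta$, reflection shows that $\Gamma(\cdot,w)$ is harmonic near $\bar S$, with fourth derivatives $O(\delta^{-4})$. Its discrete Laplacian at mesh $1/M'$ is thus $O(\delta^{-4}M^{-4})$, while the walk exits the box in expected time $O(M^2)$. The representation of the Green function through the potential kernel \cite[Proposition 4.6.2]{LL} gives
\[
\E X_uX_v=\log M'+k_0+\Gamma(u/M',v/M')-\mathfrak a(u-v)+O(\delta^{-4}M^{-2}).
\]
Apply the same formula in the four smaller boxes and add the covariance of $\Phi_1$. For $X'$ this gives the same expression, with $2M$ in place of $M'$. (When $u,v$ lie in different boxes, use $|u-v|\ge\delta M$.) Hence the covariances differ by $O(\delta^{-4}/M)$.

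Finally, replacing $f$ by $f\wedge10t$ changes both probabilities by $O(e^{-t})$. By Lemma \ref{lem-W}(a), $f\ge-Ct$ on $\{d\ge\delta/2\}$. By Harnack's inequality, the values of $f\wedge10t$ at $v/M'$ and $v/2M$ differ by $O(t/(\delta M))$ for good $v$. Lemma \ref{lem-CCK} now yields \eqref{eq-E}.

We also have $|\cE_t|\lesssim H\lesssim W^{2/p}$, by Lemmas \ref{lem-tail}(a) and \ref{lem-W}. Use this when $W\le e^{-c_0t/2}$, and \eqref{eq-E} otherwise, to get $\|\cE_t\|\lesssim e^{-ct}$. For the bound on $\av{|\cE_t|}(y)$, use \eqref{eq-E} when $y\le c_0t/4$. When $y>c_0t/4$, use $|\cE_t|\le U_t+LU_{t-\tau}$ and Lemma \ref{lem-tail}(a) with $\lambda=c_0/4$.
\end{proof}

\subsection{A mixing estimate}
We show that $L^kA$ depends on $A$ essentially only through $\av A$. With $s_Q=k\tau+\log r(z_Q)$, define
\[
\Pi_kA(f)=\sum_{Q\in\cQ_k^\circ}4^{-k}e^{-2f(z_Q)}r(z_Q)^2\,\big(P_{s_Q}\av A\big)\big(f(z_Q)-2\log r(z_Q)\big).
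\]
The term indexed by $Q$ equals $\E A(f(z_Q)+2k\tau-\sqrt{s_Q}\,\mathcal G-\Theta)$, where $\mathcal G$ is an independent standard normal variable. Two properties follow from the definition, the first by integrating out $\Theta(z_Q)$ and the second by subharmonicity on each $Q$:
\begin{align}
&\av{|\Pi_kA|}\le P_{k\tau}|\av A|,\label{eq-Pi1}\\
&\text{if }|\av A(y)|\le b_1+b_2e^{\theta y}\text{ for all }y,\text{ then }|\Pi_kA|\le Cb_1H+C_kb_2W.\label{eq-Pi2}
\end{align}

\begin{prop}\label{prop-mix}
$\|L^kA-\Pi_kA\|\lesssim2^{-\kappa k}\|A\|$ for all $k\ge1$.
\end{prop}
\begin{proof}
Let $\|A\|=1$. By Lemma \ref{lem-W}(b), only $Q\in\cQ_k^\circ$ need be considered. Fix such a $Q$ and put $\lambda=2^{-k}/d(z_Q)\le1/10$. Use coordinates centered at $z_Q$ in which $Q$ has side one, and let $\D_\rho$ be the disc of radius $\rho$ about $0$. Then $Q\subset\D_1$, and $\D_{1/\lambda}$ lies in the original square.

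Let $\Xi$ have covariance $G_{\D_1}-G_Q$. Let $\zeta_n$ be complex variables with independent standard normal real and imaginary parts, independent of each other and of $\Xi$. Put
\begin{equation}\label{eq-theta}
\Theta_\lambda(z)=\Xi(z)+\sum_{n\ge1}\sqrt{(1-\lambda^{2n})/n}\,\re(\zeta_nz^n),\qquad z\in Q.
\end{equation}
Recall that $G_{\D_\rho}(z,w)=\log(\rho/|z-w|)-\sum_n\re\big((z\bar w)^n\big)/(n\rho^{2n})$. This shows that $\Theta_0$ has the covariance required of $\Theta$, and that in law
\[
\Phi_k|_Q=\Theta_\lambda+\xi+\psi,\qquad\Theta=\Theta_\lambda+\psi',
\]
with independent summands. Here $\xi$ is an $N(0,\log(1/\lambda))$ constant, $\psi$ has covariance $G_S-G_{\D_{1/\lambda}}$, and $\psi'=\sum\lambda^nn^{-1/2}\re(\zeta_n'z^n)$ with $\zeta'_n$ copies of $\zeta_n$. Both $\psi$ and $\psi'$ are harmonic in $\D_{1/\lambda}$, with bounded variance in $\D_{3/(4\lambda)}$. Also $\psi'(0)=0$ and $\var(\xi+\psi(0))=s_Q$.

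For $\varphi$ harmonic in $\D_{1/\lambda}$, let $J(\varphi)=\E A(\varphi+2k\tau-\xi-\Theta_\lambda)$. We claim that
\begin{equation}\label{eq-J}
|J(\varphi)-J(\varphi(0))|\lesssim\lambda^{1-p^2/2}\,2^{-2pk}e^{-pm},\qquad m=\inf_{\D_{1/(2\lambda)}}\varphi.
\end{equation}
Put $e=\varphi(0)-m$. By Harnack's inequality, $\varphi\ge m+2e/3$ and $|\nabla\varphi|\lesssim\lambda e$ on $\D_1$. The Cameron--Martin norm of $\varphi-\varphi(0)$, with respect to the series in \eqref{eq-theta}, is comparable to its Dirichlet norm on $\D_1$, and so is $O(\lambda e)$. Let $\varphi_u=\varphi(0)+u(\varphi-\varphi(0))$ for $0\le u\le1$. Then
\[
\frac d{du}J(\varphi_u)=\E\big[\mathcal G'A(\varphi_u+2k\tau-\xi-\Theta_\lambda)\big],
\]
where $\mathcal G'$ is centered Gaussian, independent of $\xi$, with standard deviation $O(\lambda e)$. Bound $|A|$ by $W$, integrate out $\xi$, and use H\"older's inequality with Lemma \ref{lem-W}(c). The derivative is at most $C\lambda e\cdot\lambda^{-p^2/2}2^{-2pk}\exp(-pm-2pe/3)$, which proves \eqref{eq-J}.

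Now $\E A(f_Q)=\E J(f-\psi)$, while the $Q$-term of $\Pi_kA(f)$ is $\E J(f(z_Q)-\psi(0)-\psi')$. The two arguments of $J$ agree at $0$. Apply \eqref{eq-J} to both, and use subharmonicity to bound the suprema of $e^{-pf}$, $e^{p\psi}$ and $e^{p\psi'}$. In the original coordinates, the difference is at most a constant times
\[
\lambda^{1-\theta^2/2}\,4^{-k}d(z_Q)^{2p-2}\cdot d(z_Q)^{-2}\int_{|z-z_Q|<3d(z_Q)/4}e^{-pf}.
\]
We have $\lambda^{1-\theta^2/2}\le2^{-\kappa k}d(z_Q)^{-\kappa}$. A point $z$ lies in $O(4^kd(z)^2)$ of the discs of integration, and $d(z_Q)\asymp d(z)$ for each of them. Summing over $Q$ gives $C2^{-\kappa k}W(f)$.
\end{proof}

\section{The averaged equation}\label{sec-scalar}
Theorem \ref{thm-func} will be proved in three rounds. In this section and the next, we fix
\[
(a,a')\in\{(0,\tfrac25),\ (\tfrac25,\tfrac45),\ (\tfrac45,1)\}
\]
and assume that
\begin{equation}\label{eq-hyp}
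\|D_t\|\lesssim t^{-a}\quad\text{for all }t\ge2.
\end{equation}
This is known for $a=0$, and we will deduce it with $a'$ in place of $a$. Fix $T\ge2$ and put
\[
\beta_t=(t\wedge T)^{-a'},\qquad\Lambda=1+\sup_t\|D_t\|/\beta_t<\infty.
\]
\emph{No constant below depends on $T$.} Note that $\beta_t\ge t^{-a'}\ge1/t$, and $\beta_u\le2\beta_t$ for $u\ge t/2$. By \eqref{eq-lip} and \eqref{eq-shift},
\begin{equation}\label{eq-Dtk}
\|D_{t,k}\|\lesssim(\Lambda+k)\beta_t.
\end{equation}
The main result of this section is the following proposition.

\begin{prop}\label{prop-scalar}
There is an absolute constant $\alpha>0$ such that, for all $t\ge2$ and $y\in\R$,
\[
\Big|\av{D_t}(y)+\frac{\alpha y_+^3}{2t}\Big|\lesssim(\Lambda+y^2)\beta_t+t^{-4/3}y^4.
\]
\end{prop}

The point is that the coefficient of $\Lambda$ is bounded in $y$, whereas the trivial bound is $C\Lambda\beta_te^{\theta y}$.

Write $\omega_t=\av{U_t}$, $\omega_\infty=\av{U_\infty}$ and $\nu=\av{\cN U_\infty}$. For a function $\varphi$ on $\R$, put $\mathsf S_u\varphi(x)=e^{2\sigma_u}\varphi(x-\sigma_u)$ and $\hat\varphi(\lambda)=\int e^{\lambda x}\varphi(x)dx$. Note that $e^{2\sigma_u}\asymp u^{-3/2}$ and $\omega_u=\mathsf S_u\av{U_{u,0}}$. By \eqref{eq-heat},
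\begin{equation}\label{eq-scalar}
\omega_u=P_\tau\omega_{u-\tau}-\mathsf S_u\av{\cN U_{u,1}-\cE_{u,0}},\qquad\omega_\infty=P_\tau\omega_\infty-\nu.
\end{equation}

\subsection{The stationary profile}
\begin{lemma}\label{lem-profile}
There are $\alpha>0$ and $b\in\R$ such that $g(y)=\omega_\infty(y)-\alpha(y-b)_+$ satisfies $|g(y)|\lesssim e^{-c|y|}$, and $|g(y+\delta)-g(y)|\lesssim|\delta|e^{-c|y|}$ for $|\delta|\le1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem-N} and \eqref{eq-lip}, $\nu$ satisfies the two bounds claimed for $g$. Moreover $0<\nu(y)\lesssim e^{2y}\wedge e^{-\theta|y|}$ and $\omega_\infty(y)\lesssim e^{2y}\wedge e^{\theta y}$. Thus $\hat\nu$ is analytic for $-2<\re\lambda<\theta$, and $\hat\omega_\infty$ converges for $\re\lambda=-1$. By \eqref{eq-scalar},
\[
P_\tau\omega_\infty(y)=\frac1{2\pi i}\int_{\re\lambda=-1}e^{-\lambda y}\,\frac{e^{\lambda^2\tau/2}\,\hat\nu(\lambda)}{e^{\lambda^2\tau/2}-1}\,d\lambda.
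\]
The integrand has Gaussian decay on vertical lines, so this function and its derivative are $O(e^y)$. The only pole with $-1\le\re\lambda\le\theta/2$ is the double pole at $0$. Moving the contour to $\re\lambda=\theta/2$ gives $P_\tau\omega_\infty(y)=\alpha(y-b)+O(e^{-\theta y/2})$, and likewise for the derivative. Here $\alpha=2\hat\nu(0)/\tau$ and $b=\hat\nu'(0)/\hat\nu(0)$. Subtracting $\nu$ completes the proof.
\end{proof}

\subsection{An approximate solution}
The coefficients in $\varsigma_t$ are determined by the next lemma.

\begin{lemma}\label{lem-Y}
There is a bounded solution $Y$ of $\partial_uY=\frac12\partial_x^2Y$ on $[2,\infty)\times\R$ such that $Y(u,x)=O(e^{-x})$ for bounded $u$, and
\begin{equation}\label{eq-Y}
e^{-2\sigma_u}Y(u,\sigma_u+y)=\alpha(y-b)-\frac{\alpha y^3}{2u}+O\Big(\frac{1+y^2}u+\frac{y^4}{u^{4/3}}\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $a_2=\frac38(5-6\log2)$. Using the principal branch of the logarithm, define
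\[
Y_0(u,x)=\frac1{2\pi i}\int_{i\R}\lambda^{1+3\lambda/2}\,(1+a_2\lambda^2\log\lambda)\,e^{\lambda^2u/2-\lambda x}\,d\lambda.
\]
This is a real bounded solution of the heat equation. Moving the contour to $\re\lambda=1$ gives the decay in $x$. Substituting $\lambda=\mu/\sqrt u$ and $x=\xi-\frac34\log u$, we get
\[
uY_0=\frac1{2\pi i}\int_{i\R}\mu\,e^{\mu^2/2}\exp\Big(\frac{\mu(\frac32\log\mu-\xi)}{\sqrt u}\Big)\Big(1+\frac{a_2\mu^2}u\log\frac\mu{\sqrt u}\Big)d\mu.
\]
The argument of the middle exponential has nonpositive real part. We may therefore expand it to third order, with a remainder bounded by the modulus of the fourth-order term. The resulting integrals are values and derivatives of
\[
I(s)=\frac1{2\pi i}\int_{i\R}\mu^se^{\mu^2/2}d\mu=\frac1\pi\,2^{(s-1)/2}\,\Gamma\Big(\frac{s+1}2\Big)\cos\frac{\pi s}2,
\]
where $\Gamma$ is now Euler's function. With $\ell_s=\frac12\big(\log2+(\Gamma'/\Gamma)(\frac{s+1}2)\big)$, we have
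\begin{gather*}
I(1)=I(3)=0,\qquad I(2)=-1/\sqrt{2\pi},\qquad I(4)=3/\sqrt{2\pi},\\
I'(2)=\ell_2I(2),\qquad I'(3)=1,\qquad I''(3)=2\ell_3,\qquad I'(4)=\ell_4I(4).
\end{gather*}
Also $\ell_3-\ell_2=\log2-\frac12$ and $\ell_4-\ell_2=\frac13$. In terms of $\zeta=\xi-\frac32\ell_2$, the expansion reads
\begin{align*}
\sqrt{2\pi}\,u^{3/2}Y_0={}&\zeta+\sqrt{\frac{2\pi}u}\Big(a_2+\tfrac94\big(\log2-\tfrac12\big)-\tfrac32\zeta\Big)+\frac{3a_2\log u}{2u}\big(\zeta-\tfrac12\big)\\
&-\frac{\zeta^3}{2u}+O\Big(\frac{1+\zeta^2}u+\frac{\zeta^4}{u^{4/3}}\Big).
\end{align*}
Since $a_2+\frac94(\log2-\frac12)=\frac34$, the first line on the right equals
\[
\zeta+(2\zeta-1)\varsigma_u=e^{2\varsigma_u}(\zeta-\varsigma_u)+O((1+|\zeta|)/u).
\]
Put $Y(u,x)=\alpha\sqrt{2\pi}\,Y_0(u,x-b+\frac32\ell_2)$. Then $x=\sigma_u+y$ corresponds to $\zeta=y-b+\varsigma_u$, and \eqref{eq-Y} follows.
\end{proof}

Define
\[
\app_u=Y(u,\cdot)\,\one_{(\sigma_u+b,\infty)}+\mathsf S_ug.
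\]

\begin{lemma}\label{lem-res}
For $u\ge10$, $\ \big|P_\tau\app_{u-\tau}-\app_u-\mathsf S_u\nu\big|(\sigma_u+y)\lesssim u^{-5/2}e^{-c|y|}$.
\end{lemma}
\begin{proof}
Let $\chi=\one_{(\sigma_u+b,\infty)}$ and $R(x)=Y(u-\tau,x)-\alpha e^{2\sigma_u}(x-\sigma_u-b)$. Since $|\sigma_u-\sigma_{u-\tau}|\lesssim1/u$, \eqref{eq-Y} gives $|R(\sigma_u+y)|\lesssim u^{-5/2}(1+y^4)$. By this and Lemma \ref{lem-profile}, $\app_{u-\tau}$ differs from
\[
Y(u-\tau,\cdot)\chi+\mathsf S_ug=\mathsf S_u\omega_\infty+\chi R
\]
by $O(u^{-5/2}e^{-c|y|})$ at $\sigma_u+y$. As $P_\tau$ preserves affine functions, $\app_u=\mathsf S_u\omega_\infty+\chi P_\tau R$. By \eqref{eq-scalar}, it only remains to bound $P_\tau(\chi R)-\chi P_\tau R$. This is $O(u^{-5/2}e^{-|y|})$, by the Gaussian decay of $\gamma_\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-scalar}}
For $y\le0$ the trivial bound suffices. For bounded $t$ we may use $\omega_t\lesssim1$ and Lemma \ref{lem-profile}. So let $t$ be large and $y>0$. In this subsection $u$ ranges over $(t+\tau\Z)\cap[10,\infty)$, with smallest element $u_0$. Put
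\[
\Delta_u=\omega_u-\app_u,\qquad\varrho_{u_0}=-\Delta_{u_0},\qquad\varrho_u=P_\tau\Delta_{u-\tau}-\Delta_u\quad(u>u_0).
\]
Then
\begin{equation}\label{eq-Delta}
\Delta_t=-\sum_{u\le t}P_{t-u}\varrho_u.
\end{equation}
By \eqref{eq-scalar}, Proposition \ref{prop-rec} and Lemmas \ref{lem-N} and \ref{lem-res},
\begin{equation}\label{eq-rho}
|\varrho_u(\sigma_u+x)|\lesssim u^{-3/2}\,(u^{-a}\wedge\Lambda\beta_u)\,e^{-c|x|}.
\end{equation}
For $u=u_0$ this follows from Lemmas \ref{lem-tail}(a) and \ref{lem-Y}. In addition, Proposition \ref{prop-limit} and dominated convergence give
\begin{equation}\label{eq-small}
\int|\varrho_u|=o(u^{-3/2}).
\end{equation}

\medskip\noindent{\bf Step 1: moment identities.}
Fix a small $\lambda<0$. We have $\omega_u(x)\lesssim1\wedge e^{2x}$, and $Y$ is bounded. Hence $\hat\Delta_u(\lambda)$ grows at most polynomially in $u$. Take Laplace transforms in \eqref{eq-Delta} at a time $u\to\infty$. This gives the analog of the identity in \cite{BBD2}:
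\begin{equation}\label{eq-magic}
\sum_u\int e^{\lambda x-\lambda^2u/2}\varrho_u(x)\,dx=0.
\end{equation}
We claim that
\begin{equation}\label{eq-mom}
\sum_u\int\varrho_u=\sum_u\int x\varrho_u=0,\qquad\text{and, if }a=\tfrac45,\quad\sum_u\int(x^2-u)\varrho_u=0.
\end{equation}
The first identity follows on letting $\lambda\uparrow0$, by \eqref{eq-rho} and dominated convergence. Subtracting it from \eqref{eq-magic} and dividing by $\lambda$ gives
\[
\sum_ue^{-\lambda^2u/2}\int\frac{e^{\lambda x}-1}\lambda\,\varrho_u+\sum_u\frac{e^{-\lambda^2u/2}-1}\lambda\int\varrho_u=0.
\]
The first sum tends to $\sum_u\int x\varrho_u$, and the second tends to $0$ by \eqref{eq-small}. For the third identity, subtract the first two from \eqref{eq-magic} and divide by $\lambda^2$. Then use $|e^{\lambda x-\lambda^2u/2}-1-\lambda x|\lesssim\lambda^2(u+x^2)e^{|\lambda x|}$ and dominated convergence.

\medskip\noindent{\bf Step 2: reflection.}
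We show that
\begin{equation}\label{eq-odd}
|\Delta_t(\sigma_t+y)-\Delta_t(\sigma_t-y)|\lesssim t^{-3/2}(\Lambda\beta_t+yt^{-a'}).
\end{equation}
The term $u=t$ of \eqref{eq-Delta} is covered by \eqref{eq-rho}. A term $u<t$ contributes $-\int K(u,x)\varrho_u(x)dx$, where
\[
K(u,x)=\gamma_{t-u}(x-\sigma_t-y)-\gamma_{t-u}(x-\sigma_t+y).
\]
Since $\sup_w\sum_{j\ge1}|\gamma'_{j\tau}(w)|<\infty$, we have $\sum_{u<t}|K(u,\sigma_t+x)|\lesssim|x|$ uniformly in $y$. For $t/2<u<t$ we have $|\sigma_u-\sigma_t|\lesssim1$. By \eqref{eq-rho}, these times contribute $O(t^{-3/2}\Lambda\beta_t)$ in total.

For $0\le u\le t/2$, we have $\partial_uK=-\frac12\partial_x^2K$ and
\begin{equation}\label{eq-K}
|\partial_x^jK|\lesssim yt^{-(j+2)/2}\quad(j\le5),\qquad
|\partial_x^jK|\lesssim y(|x|+\log t)\,t^{-(j+3)/2}\quad(j=0,2,4).
\end{equation}
The second bound follows from the first because $K$ is odd in $x-\sigma_t$. Let
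\[
K_1=K(0,0)+x\,\partial_xK(0,0),\qquad K_2=K_1+\tfrac12(x^2-u)\,\partial_x^2K(0,0).
\]
Take $i=1$ if $a<1/2$, and $i=2$ if $a=4/5$. By \eqref{eq-mom},
\begin{equation}\label{eq-split}
\sum_{u\le t/2}\int K\varrho_u=\sum_{u\le t/2}\int(K-K_i)\varrho_u-\sum_{u>t/2}\int K_i\varrho_u.
\end{equation}
Taylor's formula and \eqref{eq-K} give
\[
|K-K_1|\lesssim yt^{-5/2}(|x|+\log t)(u+x^2),\qquad|K_1|\lesssim yt^{-3/2}(|x|+\log t).
\]
Recall that $|\sigma_u|\lesssim\log u$. If $a<1/2$, then by \eqref{eq-rho} both sums on the right of \eqref{eq-split} are $O(yt^{-2-a}\log t)=O(yt^{-3/2-a'})$. Similarly,
\begin{align*}
|K-K_2|&\lesssim yt^{-5/2}\big(|x|^3+u|x|+u^2t^{-1}(|x|+\log t)\big),\\
|K_2|&\lesssim yt^{-3/2}(|x|+\log t)+yt^{-5/2}(u+x^2)\log t.
\end{align*}
If $a=4/5$, the weight in \eqref{eq-rho} is at most $u^{-23/10}$, and both sums are $O(yt^{-5/2})$. This proves \eqref{eq-odd}.

\medskip
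By the definition of $\app_t$, for every $x\in\R$,
\[
\av{D_t}(x)=e^{-2\sigma_t}\Delta_t(\sigma_t+x)+\big(e^{-2\sigma_t}Y(t,\sigma_t+x)-\alpha(x-b)\big)\one_{x>b}.
\]
Taking $x=-y$ and using the trivial bound, we get $e^{-2\sigma_t}|\Delta_t(\sigma_t-y)|\lesssim\Lambda\beta_t$. Now take $x=y$ and apply \eqref{eq-odd} and \eqref{eq-Y}. \qed

\section{A contraction estimate}\label{sec-contr}
We keep the assumption \eqref{eq-hyp} and the notation $\Lambda,\beta_t$, and take $t$ large. We first move the absolute value inside the average.

\begin{lemma}\label{lem-abs}
$\av{|D_t|}(y)\lesssim(\Lambda+e^{\theta y})\beta_t$ for all $y\in\R$.
\end{lemma}
\begin{proof}
For $y\le1$, use $|D_t|\le\Lambda\beta_tW$. For $y\ge t/2$, Lemmas \ref{lem-tail}(a) and \ref{lem-profile} give $\av{|D_t|}(y)\lesssim t^{3/2}+y\lesssim t^{-1}e^{\theta y}$. For $1<y<t/2$, apply \eqref{eq-duhamel} with $k=\lceil y\rceil$. By Proposition \ref{prop-scalar}, \eqref{eq-shift}, \eqref{eq-lip} and Lemma \ref{lem-profile},
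\[
|\av{D_{t,k}}(x)|\lesssim(\Lambda+k^2+x^4)\beta_t,\qquad x\in\R.
\]
Proposition \ref{prop-mix}, \eqref{eq-Pi1} and \eqref{eq-Dtk} then give
\[
\av{|L^kD_{t,k}|}(y)\lesssim(\Lambda+y^4)\beta_t+2^{-\kappa k}(\Lambda+k)\beta_te^{\theta y}\lesssim(\Lambda+y^4)\beta_t,
\]
because $\theta<\kappa\tau$. By Lemma \ref{lem-N}, Proposition \ref{prop-rec} and \eqref{eq-heat}, the sum in \eqref{eq-duhamel} contributes at most
\[
C(\Lambda+k)\beta_t\sum_{j<k}(P_{j\tau}e^{-c|\cdot|})(y)\lesssim k(\Lambda+k)\beta_t\,e^{c^2k\tau/2-cy}\lesssim\Lambda\beta_t,
\]
where we take $c\le1$.
\end{proof}

To make the coefficient of $\Lambda$ small, we use the damping caused by the other squares. Define
\[
\cK_{t,j}A(f)=\sum_{Q\in\cQ_1}\E\Big[A(f_Q)\prod_{Q'\ne Q}\big(1-(U_{t,j}\wedge U_\infty)(f_{Q'})\big)\Big].
\]
Let $\cK$ be the same operator with $U_\infty$ in place of $U_{t,j}\wedge U_\infty$. Both are bounded by $L$ on nonnegative functionals. Telescoping the product in $\cT$ gives
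\begin{equation}\label{eq-kill}
|D_{t,j}|\le\cK_{t,j+1}|D_{t,j+1}|+|\cE_{t,j}|.
\end{equation}

\begin{lemma}\label{lem-recur}
For each $y_0\in\R$,
\[
\lim_{n\to\infty}\limsup_{t\to\infty}\,\sup_{y\ge y_0}e^{-\theta y}\av{\cK_{t,1}\cdots\cK_{t,n}H}(y)=0.
\]
\end{lemma}
\begin{proof}
Since $LH=H$, the functionals $\cK^nH$ decrease to some $H_\infty\le H$, and $H_\infty=\cK H_\infty$. The function $\varphi=\av{H_\infty}$ takes values in $[0,1]$, and
\[
\psi:=P_\tau\varphi-\varphi=\av{(L-\cK)H_\infty}\ge0.
\]
Telescoping gives $\sum_jP_{j\tau}\psi\le1$. As $\sum_j\gamma_{j\tau}\equiv\infty$, we must have $\psi=0$ a.e. Since $U_\infty>0$ everywhere, $\psi(y)=0$ forces $\av{LH_\infty}(y)=0$. Hence $\varphi=0$ a.e.

The average in the statement is at most $P_\tau\av{\cK_{t,2}\cdots\cK_{t,n}H}$. The function to which $P_\tau$ is applied is bounded by $1$. By Proposition \ref{prop-limit} and dominated convergence, it tends pointwise to $\av{\cK^{n-1}H}$ as $t\to\infty$, and this tends to $0$ a.e.\ as $n\to\infty$. After convolution with $\gamma_\tau$, both limits are locally uniform. The factor $e^{-\theta y}$ takes care of large $y$.
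\end{proof}

\begin{lemma}\label{lem-contr}
For every $\epsilon>0$ there are $C_\epsilon$ and $t_\epsilon$ such that $\av{|D_t|}(y)\le(\epsilon\Lambda+C_\epsilon)\beta_te^{\theta y}$ for all $t\ge t_\epsilon$ and $y\in\R$.
\end{lemma}
\begin{proof}
H\"older's inequality, Lemma \ref{lem-W}(c) and \eqref{eq-left} give $\av{\cK_{t,1}W}(y)\lesssim e^{(\theta+3)y}$. By \eqref{eq-kill} and \eqref{eq-Dtk}, the claim holds for $y\le y_0$, if $y_0=y_0(\epsilon)$ is sufficiently negative.

Now fix $n$, and let $t$ be large depending on $n$. By Lemma \ref{lem-abs} and \eqref{eq-shift},
\[
\av{|D_{t,2n}|}(y)\le(C\Lambda+C_ne^{\theta y})\beta_t.
\]
Apply \eqref{eq-kill} $n$ times with $\cK_{t,j}\le L$, and then Proposition \ref{prop-mix} and \eqref{eq-Pi2}. This gives
\[
|D_{t,n}|\le L^n|D_{t,2n}|+C_n\beta_tW\le C\Lambda\beta_tH+(C2^{-\kappa n}\Lambda+C_n)\beta_tW.
\]
Apply \eqref{eq-kill} $n$ more times. We keep the damping on the first term, and use Lemma \ref{lem-W}(b) on the second:
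\[
\av{|D_t|}(y)\le C\Lambda\beta_t\av{\cK_{t,1}\cdots\cK_{t,n}H}(y)+\big(C2^{-(\kappa-\theta^2/2)n}\Lambda+C_n\big)\beta_te^{\theta y}.
\]
By Lemma \ref{lem-recur}, a large enough $n$ gives the claim for $y\ge y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-func}]
Fix $k$ and $\epsilon$. For large $t$, Lemma \ref{lem-contr} and \eqref{eq-shift} give $\av{|D_{t,k}|}(y)\le(C\epsilon\Lambda+C_{k,\epsilon})\beta_te^{\theta y}$. By \eqref{eq-kill}, Proposition \ref{prop-mix} and \eqref{eq-Pi2},
\[
\|D_t\|\le\big\|L^k|D_{t,k}|\big\|+C_k\beta_t\le\big(C2^{-\kappa k}\Lambda+C_k\epsilon\Lambda+C_{k,\epsilon}\big)\beta_t.
\]
Choose $k$, and then $\epsilon$, so that the coefficient of $\Lambda$ is at most $1/2$. Then $\|D_t\|/\beta_t\le\Lambda/2+C$ for all $t\ge t_0$, where $t_0$ does not depend on $T$. For $t\le t_0$ the ratio is at most $Ct_0$. Hence $\Lambda\lesssim1$ uniformly in $T$. Letting $T\to\infty$ gives \eqref{eq-hyp} with $a'$ in place of $a$. Three rounds prove the theorem.
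\end{proof}

From now on, \eqref{eq-Dtk} and Proposition \ref{prop-scalar} hold with $\Lambda\lesssim1$ and $\beta_t=1/t$.

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-opt}}\label{sec-proofs}
For $x\in\R$, let
\[
F_t(x)=1-U_t(x+\sigma_t),\qquad F(x)=1-U_\infty(x)=\E e^{-X},\quad\text{where }X=Z(S)e^{-2x}.
\]
Then $F_t$ is the distribution function of $\max h^t-2t-\sigma_t$, and $\mu_\infty$ has distribution function $F(\sqrt{\pi/2}\,x)$. Differentiating, and using Lemma \ref{lem-tail}, we get
\begin{equation}\label{eq-F}
0<F'(x)\le2(1-F(x)),\qquad F'(x)+|F''(x)|\lesssim(1-F(x))\wedge F(x+1)\lesssim e^{-|x|}.
\end{equation}
Take $t=\log(N-1)$. Then $\sqrt{2/\pi}\,(2t+\sigma_t)=\hat m_N+O(1/N)$, and $\eta_N^*=\sqrt{2/\pi}\,(\max h^t)_+$. The shift $O(1/N)$ is negligible by \eqref{eq-F}, and the positive part is negligible by Lemma \ref{lem-tail}(c). It therefore suffices to prove both theorems for $F_t$ and $F$, with $t$ large.

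\subsection{The upper bound}
\begin{lemma}\label{lem-incr}
For $|x|\le\log t$ and $\delta=t^{-3}$,
\[
|D_t(x)|+\delta^{-1}|D_t(x+\delta)-D_t(x)|\lesssim t^{-1}e^{-|x|}.
\]
\end{lemma}
\begin{proof}
Let $k_*=\lceil100\log t\rceil$. Starting from $S$, repeatedly quarter each square that touches $\partial S$, and stop at generation $k_*$. Let $\cB_k\subset\cQ_k$ be the set of resulting squares of generation $k$ that do not touch $\partial S$, and let $\cB=\bigcup_k\cB_k$. Then $|\cB_k|\lesssim2^k$, and $\cB_2$ consists of the four central squares.

Let $\Phi$ have covariance $G_S-\sum G_Q$, the sum being over all the resulting squares. Realize the obstacles jointly as $x_Q=x+2k(Q)\tau-\Phi\circ\iota_Q$, where $k(Q)$ is the generation of $Q$. Apply the recursion at each quartered square. By Proposition \ref{prop-rec} and Lemma \ref{lem-W}(b), the errors total at most $C2^{k_*}e^{-ct}W(x)$. Dropping the factors that correspond to squares touching $\partial S$ costs at most $C2^{-\kappa k_*}W(x)$. The same steps apply to $U_\infty$.

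Order $\cB$ by increasing generation and telescope. For $|x|\le\log t+1$ we obtain
\begin{gather*}
D_t(x)=\sum_{Q\in\cB}R_Q(x)+O(t^{-10}e^{-|x|}),\\
R_Q(x)=\E\Big[D_{t,k(Q)}(x_Q)\prod_{Q'\prec Q}\big(1-U_{t,k(Q')}(x_{Q'})\big)\prod_{Q'\succ Q}\big(1-U_\infty(x_{Q'})\big)\Big].
\end{gather*}

Fix $Q\in\cB_k$. Let $\chi$ be obtained from $1\wedge2^kd$ by harmonic extension into each of the resulting squares. Then $0\le\chi\le1$, and $\chi=1$ on the squares of $\cB$ of generation at most $k$. The Dirichlet energy of $\chi$ is $O(2^k)$, so $\chi$ lies in the Cameron--Martin space of $\Phi$, with norm $O(2^{k/2})$.

To differentiate $R_Q$, replace $x$ by $x+\epsilon$ and $\Phi$ by $\Phi+\epsilon\chi$. The Cameron--Martin density contributes a centered Gaussian factor $\mathcal G$ of variance $O(2^k)$. The only obstacles that move are those of generation greater than $k$, and they move by $\epsilon(1-\chi)$. Given $\Phi$, the product of their factors has the form $\E e^{-X'}$, where $X'$ is a sum of integrals against independent copies of $Z$. Its derivative is therefore bounded by $2\E X'e^{-X'}\le1$. Choosing $Q_0\in\cB_2\setminus\{Q\}$, we get
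\[
|R_Q(x)|+|R_Q'(x)|\lesssim\frac kt\,\E\Big[W(x_Q)\,(1+|\mathcal G|)\,\big(1-(U_{t,2}\wedge U_\infty)(x_{Q_0})\big)\Big].
\]
On the squares of $\cB$ we have $\var\Phi\circ\iota_Q\le C-\log r$. By Lemma \ref{lem-W}(c), $\|W(x_Q)\|_q\lesssim e^{-px}2^{-2pk}$. H\"older's inequality with exponents $q,22,22$, together with \eqref{eq-left}, bounds the right side above by $Ckt^{-1}2^{k/2-2pk}e^{-|x|}$. Summing over $Q\in\cB$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Lemma \ref{lem-incr} for $|x|\le\log t$, and Lemma \ref{lem-tail}(b,c) for $|x|>\log t$, give $\int|F_t-F|\lesssim1/t$. This is the statement about the mean.

The function $F_t$ is absolutely continuous. It is also log-concave by Pr\'ekopa's theorem, being the Gaussian measure of a translated orthant. Let $|x|\le\log t$ and $\delta=t^{-3}$. By Lemma \ref{lem-incr} and \eqref{eq-F},
\[
J:=\delta^{-1}(F_t(x+\delta)-F_t(x))=F'(x)+O(t^{-1}e^{-|x|}).
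\]
For almost every such $x$ with $F_t(x)\ge t^{-2}$, log-concavity gives
\[
F_t'(x)\ge\frac{F_t(x)}\delta\log\frac{F_t(x+\delta)}{F_t(x)}\ge J-\frac{\delta J^2}{2F_t(x)}\ge F'(x)-Ct^{-1}e^{-|x|}.
\]
The set where $|x|>\log t$ or $F_t(x)<t^{-2}$ has $dF$-measure $O(1/t)$, by \eqref{eq-F} and Lemma \ref{lem-incr}. Hence the total variation distance, which equals $\int(F'-F_t')_+$, is $O(1/t)$.
\end{proof}

\subsection{The lower bound}
The cubic term in Proposition \ref{prop-scalar} changes the shape of the distribution, and cannot be absorbed by a translation. The corresponding term for the Fisher--KPP equation appears in \cite[Section 5]{BBD2}.

\begin{proof}[Proof of Theorem \ref{thm-opt}]
We first show that, for all large $x$,
\begin{equation}\label{eq-cubic}
\limsup_{t\to\infty}\,tD_t(x)\le e^{-2x}(-cx^3+Cx^2).
\end{equation}
Apply \eqref{eq-duhamel} to the constant obstacle $x$, with $k=\lceil x\rceil$. The terms $\cE_{t,j}$ contribute $o(1/t)$. For $Q\in\cQ_j$ we have $\var\Phi_j\circ\iota_Q\le j\tau-\log r$, so Lemma \ref{lem-W}(c) gives
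\[
L^j(W^q)(x)\lesssim e^{-pqx}\,2^{j(pq-2)^2/2}.
\]
By Lemma \ref{lem-N} and \eqref{eq-Dtk}, the nonlinear terms therefore contribute $O(t^{-1}e^{-2x})$. By Proposition \ref{prop-mix}, replacing $L^k$ by $\Pi_k$ costs $O(kt^{-1}2^{-\kappa k}e^{-px})=O(t^{-1}e^{-2x})$.

Finally, Proposition \ref{prop-scalar}, \eqref{eq-shift} and \eqref{eq-lip} give
\[
t\av{D_{t,k}}(y)\le-\tfrac\alpha2y_+^3+C(k^2+y^2)+C_kt^{-1/3}(1+y^4).
\]
Insert this into the definition of $\Pi_k$. We have $s_Q\le k\tau$ and $x-2\log r(z_Q)\ge x$. By Jensen's inequality, $P_{s_Q}$ applied to $y_+^3$ is at least $x^3$ at this point. Since $\sum_Q4^{-k}r(z_Q)^2\gtrsim1$ and $r^2\log^2r$ is bounded, \eqref{eq-cubic} follows.

Suppose now that the theorem fails. Then there are numbers $a_t$ with $\sup_x|F_t(x)-F(x+a_t)|=o(1/t)$ along a sequence $t\to\infty$. By Theorem \ref{thm-func}, $F(a_t)-F(0)=O(1/t)$. Since $F'$ is continuous and positive, $|a_t|\le C_1/t$ for some $C_1$. Along this sequence, \eqref{eq-F} and \eqref{eq-BDZ} give, for each $x\ge1$,
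\[
\limsup\,t|D_t(x)|\le C_1F'(x)\le CC_1xe^{-2x}.
\]
For large $x$ this contradicts \eqref{eq-cubic}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBD1} J. Berestycki, \'E. Brunet and B. Derrida. Exact solution and precise asymptotics of a Fisher--KPP type front. \emph{J. Phys. A} 51, 035204. arXiv:1705.08416.
\bibitem{BBD2} J. Berestycki, \'E. Brunet and B. Derrida. A new approach to computing the asymptotics of the position of Fisher--KPP fronts. \emph{EPL} 122 (2018). arXiv:1802.03262.
\bibitem{BL16} M. Biskup and O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345 (2016). arXiv:1306.2602.
\bibitem{BL18} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).
\bibitem{BL20} M. Biskup and O. Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375 (2020).
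\bibitem{BDG} E. Bolthausen, J.-D. Deuschel and G. Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29 (2001).
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69 (2016). arXiv:1301.6669.
\bibitem{BZ} M. Bramson and O. Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato. Central limit theorems and bootstrap in high dimensions. \emph{Ann. Probab.} 45 (2017).
\bibitem{CCKK} V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Improved central limit theorem and bootstrap approximations in high dimensions. \emph{Ann. Statist.} 50 (2022). arXiv:1912.10529.
\bibitem{Ding} J. Ding. Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).
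\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45 (2017).
\bibitem{DZ} J. Ding and O. Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. \emph{Ann. Probab.} 42 (2014).
\bibitem{EvS} U. Ebert and W. van Saarloos. Front propagation into unstable states: universal algebraic convergence towards uniformly translating pulled fronts. \emph{Physica D} 146 (2000).
\bibitem{Graham} C. Graham. Precise asymptotics for Fisher--KPP fronts. \emph{Nonlinearity} 32 (2019). arXiv:1712.02472.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{Madaule} T. Madaule. Maximum of a log-correlated Gaussian field. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).
\bibitem{NRR} J. Nolen, J.-M. Roquejoffre and L. Ryzhik. Refined long-time asymptotics for Fisher--KPP fronts. \emph{Commun. Contemp. Math.} 21 (2019). arXiv:1607.08802.
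\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).
\end{thebibliography}

\end{document}
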